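# Semisimplicity of the cohomology of compact Shimura varieties associated to unitary groups

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. Let $G/\mathbb Q$ be the unitary group of a hermitian space of dimension $n$ over $F$ which is definite at some real place. The associated Shimura varieties $X_K$ are smooth and projective over the reflex field $E$, and their cohomology carries commuting actions of the Hecke algebra and of $\mathrm{Gal}(\overline E/E)$.

The congruence relation of Blasius and Rogawski links these two actions. It was proved at split primes by Wedhorn [We], and at inert primes for signature $(n-1,1)$, $n$ even, by Bültel and Wedhorn [BW]. It is now known in the abelian type case [DHKZ]. Like point counting, it constrains the irreducible constituents of the Galois representation. The conjecture of Grothendieck and Serre predicts that there are no extensions between these constituents. We prove this.

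**Main Theorem**: *For every prime $\ell$, every algebraic representation $\xi$ of $G$, every neat level $K$ and every $i$, the representation of $\mathrm{Gal}(\overline E/E)$ on $H^i(X_{K,\overline E},\xi\otimes\overline{\mathbb Q}_\ell)$ is semisimple.*

The signatures at the other real places are arbitrary, and the endoscopic and non-tempered parts are included. Non-compact varieties are not treated. The automorphic results which we use are listed in (1.2)–(1.4).

For $H^1$ with constant coefficients this is Faltings' theorem. Nekovář [Ne] treated quaternionic Shimura varieties. Fayad and Nekovář [FN] obtained semisimplicity of a part of the cohomology of unitary Shimura varieties, and Lee [Le] extended their method to abelian type. Lee's theorem assumes that the expected tensor factors, here exterior powers of automorphic Galois representations, are strongly irreducible with distinct Hodge–Tate weights. This often fails: for $\Lambda^2$ with $n\ge4$ and constant coefficients, the weights are never distinct.

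We deform a given Hecke eigensystem in a Taylor–Wiles family and argue in three steps.

– For a cuspidal eigensystem we show that the family is irreducible in codimension $\le1$. The tools are the congruence relation and Poincaré duality in signature $(n-2,2)$.

– For a sum of two cuspidal eigensystems we show that the mixed Selmer group vanishes in codimension $\le1$. We raise the level at two primes and lower it again. Both operations follow from invariants of quadratic forms, without Ihara's lemma. The vanishing then spreads to the centre of the family.

– We use the Hecke algebra of a Levi subgroup, through which [BW] prove the congruence relation, to show that any extension in the cohomology gives a class in one of these Selmer groups.

Patching at a point of characteristic zero with no residual hypothesis goes back to Pan and to Newton and Thorne [NT]. It gives the vanishing of adjoint Selmer groups under irreducibility or image hypotheses ([NT], [Th], [AHTW]). We also borrow Sweeting's ultraprimes [Sw], Ramakrishna's auxiliary primes, Ribet's use of the discriminant of the old forms, and the generalized matrix algebras of [BC].

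Chapter 1 collects known results, and chapters 2 and 3 set up the patching. Chapters 4 and 5 contain the first two steps, and chapter 6 deduces the vanishing theorem. Chapter 7 contains the third step and the proof of the main theorem.

## 1 Notations

**(1.1)** We fix $\ell$, an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$, and a finite extension $L/\mathbb Q_\ell$ with ring of integers $O$, enlarged when necessary. Put $d=[F^+:\mathbb Q]$. Frobenius elements are geometric. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$, and $c$ is a complex conjugation.

When the rank $n$ is understood, put $U^*=(U^c)^\vee\otimes\varepsilon^{1-n}$, and call $U$ *self-dual* if $U\cong U^*$. A representation is *strongly irreducible* if it is irreducible on all subgroups of finite index. Its *monodromy group* is the Zariski closure of its image. An endomorphism is *regular* if its eigenvalues are distinct.

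**(1.2)** A *parameter* of rank $n$ is a regular algebraic isobaric representation $\Pi=\boxplus\,\pi_i[b_i]$ of $GL_n(\mathbb A_F)$. Here $\pi_i$ is unitary, cuspidal and conjugate self-dual, and $\pi_i[b_i]$ is the Speh representation. We call $\Pi$ *tempered* if all $b_i=1$. A twist of $\pi_i$ is itself a parameter, and we suppress such twists.

There is a semisimple self-dual Galois representation
$$r=r_\Pi=\bigoplus_i r_i\otimes(1\oplus\varepsilon^{-1}\oplus\dots\oplus\varepsilon^{1-b_i}).$$
It is de Rham with distinct Hodge–Tate weights and is compatible with the local Langlands correspondence. Each $r_i$ belongs to a totally odd polarized compatible system and is pure of weight $n-b_i$ at every finite place ([BLGGT] 2.1.1, [Ca]).

A general element of $G_{F(\zeta_{\ell^\infty})}$ near the identity is regular on $\bigoplus r_i$. Otherwise two weights of a maximal torus of the monodromy group would differ by a power of $\varepsilon$. By purity, their twists occurring in $r$ in weight $n-1$ or $n$ would coincide, contradicting the distinctness of the Hodge–Tate weights.

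We use two theorems of Patrikis and Taylor ([PT] 1.7, 2.1). The compatible system of a cuspidal parameter is irreducible at infinitely many primes. Finitely many pure, regular, totally odd polarized compatible systems become sums of automorphic ones over a common CM extension.

**(1.3)** We use the following results on base change and multiplicities ([La], [CHL]; see also [KMSW] 1.7.1).

(a) The Hecke operators at the good split places act semisimply on $H^*(X_K,\xi)$. Each eigensystem belongs to a parameter $\Pi$, whose Hodge–Tate weights are determined by $\xi$. The corresponding automorphic representations have component $\Pi_v$ at each split place $v$.

(b) Suppose that $F/F^+$ is unramified at all finite places and $d$ is even. Let $G$ belong to the form $\langle1,\dots,1\rangle$, or to $\langle1,\dots,1,u,u\rangle$ with $u$ negative at exactly one real place. Let $\Pi$ be tempered of weight $\xi$ and unramified at the inert places. Consider the corresponding representation of $G(\mathbb A_f)$ which is spherical at the inert places.

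– For the definite form its multiplicity is $\le1$, and it is $1$ if $\Pi$ is cuspidal. It is also $1$ if $\Pi=\pi_1\boxplus\pi_2$ and the infinity types of the $\pi_i$ come from a CM subfield of index two which satisfies the same hypotheses as $F$. (The sign in the multiplicity formula is then a square.)

– For signature $(n-2,2)$ its multiplicity in the cohomology is $\le\binom n2$. If $\Pi$ is cuspidal, it occurs only in the middle degree, with multiplicity $\binom n2$.

We also recall that $H^i(X_K,\xi)$ is de Rham and pure of weight $i$.

**(1.4)** Choose a CM type $\Phi$, and let $(n-a_\tau,a_\tau)$ be the signature at $\tau\in\Phi$. Let $F'\supset F$ be Galois over $\mathbb Q$, and let $r^\tau$ be the $\tau$-conjugate of $r|G_{F'}$. For a tuple $V=(V^\tau)$ of $n$-dimensional representations put
$$r_\mu(V)=\bigotimes_\tau\Lambda^{a_\tau}V^\tau\otimes\varepsilon^{a_\tau(a_\tau-1)/2}.$$

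Let $p\neq\ell$ split completely in $F'$, with $K_p$ hyperspecial, and let $w\mid p$. The spherical Hecke algebra consists of the $\prod_\tau S_n$-invariant Laurent polynomials in variables $X_{\tau,j}$. We normalize these to be the eigenvalues of $r^\tau(\mathrm{Frob}_w)$. Let $\mathcal A$ be the larger ring of invariants under $\prod_\tau(S_{a_\tau}\times S_{n-a_\tau})$. It is the Hecke algebra of the centralizer of the Hodge cocharacter.

**Congruence relation**: *For each finite $O[K^p]$-module $P$, the spherical Hecke action on $R\Gamma(X_K,P)$ extends to $\mathcal A$, compatibly with the Hecke operators away from $p$. The element $\mathrm{Frob}_w$ acts as $\prod_\tau p^{-a_\tau(a_\tau-1)/2}X_{\tau,1}\cdots X_{\tau,a_\tau}$.*

In the PEL case with rational coefficients, this action is the homomorphism $\bar h$ of [We] and [BW]. In general, [DHKZ] identifies the cohomology at infinite level at $p$ with a stalk of $T_\mu$ applied to a sheaf on $\mathrm{Bun}_G$. The spectral action ([FS] X.0.1) exists for every $\ell$, because $G_{\mathbb Q_p}$ is a product of general linear groups. An element of $\mathcal A$ defines an equivariant map $\widehat G\to\mathrm{End}(r_\mu)$, and evaluating it at Frobenius gives the required endomorphism of $T_\mu$. Compatibility with the Satake isomorphism is [FS] IX.7.4.

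**(1.5)** Choose an orthogonal basis of the hermitian space and put $\theta(g)=\bar g$. This automorphism carries the Shimura datum to its complex conjugate and $\xi$ to $\xi^\vee$. It therefore identifies $X_K$ with the complex conjugate of $X_{\theta K}$ (cf. [MS]). At a split place it is conjugate to $g\mapsto{}^tg^{-1}$.

Suppose that each $K_v$ is hyperspecial, a newvector subgroup, or the parahoric subgroup of type $(1,n-1)$. Composing $\theta$ with Atkin–Lehner elements, which are diagonal at the split places, we arrange $\theta K=K$. Poincaré duality then gives a perfect pairing on the cohomology. The spherical Hecke operators and the operators $U_v$ are self-adjoint for it. It identifies the middle cohomology with a Tate twist of its conjugate dual.

**(1.6) Lemma**: *Over some CM extension of $F$, all constituents of $r_\Pi$ are strongly irreducible.*

*Proof*: The argument follows Patrikis and Xia [Xi]. We may assume $\Pi$ cuspidal. By Serre [Se] there is a Galois number field $F_1$ over which the monodromy group $H'$ of $r'\oplus\varepsilon$ is connected for every member $r'$ of the compatible system. There is also a Frobenius element whose powers are dense in a maximal torus. Its eigenvalues and the Hecke field lie in a Galois CM field $M$.

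Take $r'$ at a prime $\ell'$ whose Frobenius $\sigma$ in $F_1M$ is a complex conjugation. Let $s$ be an irreducible representation of $H'$ of weight $w$. Comparing eigenvalues of the chosen Frobenius element gives ${}^\sigma s\cong s^\vee\varepsilon^{-w}$. Given $c$, choose $\tau:F_1\to\overline{\mathbb Q}_{\ell'}$ with $\sigma\tau=\tau c$. Then the tensor equivalence $s\mapsto(s^c)^\vee\varepsilon^{-w}$ preserves $\tau$-Hodge–Tate weights.

This equivalence fixes $r'$, so it is conjugation by some $g\in GL_n$. After modification by $H'$, the element $g$ centralizes the Hodge–Tate cocharacter, which has distinct weights. So $g$ centralizes a maximal torus, and $s^c\cong s^\vee\varepsilon^{-w}$ for all $s$ and all $c$.

Hence each $\gamma$ fixing the maximal CM subfield of $F_1$ acts on $H'$ by an inner automorphism. The characteristic polynomials on the component of $\gamma$ therefore form a variety whose dimension is the rank. This variety and the rank do not depend on the prime. So at $\ell$ too, the component of $\gamma$ contains an element centralizing a maximal torus. That element fixes every weight line, hence every constituent of the identity component. ∎

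## 2 Ultraprimes and Selmer complexes

**(2.1)** Fix a finite set $S$ of places, containing those above $\ell$ and all ramification. Fix a non-principal ultrafilter on the set of positive integers $N$. Limits, and the phrase "almost all $N$", refer to it. Let $\Gamma\subset\Gamma^+$ be the ultrapowers of $G_F\subset G_{F^+}$.

An *ultraprime* is a sequence $v=(v_N)$ of split places whose norms tend to infinity. It has a Frobenius element $\varphi_v\in\Gamma$, a tame generator $\sigma_v\in\Gamma$, and a norm $q_v\in\mathbb Z_\ell^\times$. It is a *TW prime* if $q_v=1$.

Given a finite set $Q$ of ultraprimes, a function from $\Gamma^j$ to a finite set is *continuous* if it is a limit of continuous functions on the groups $G_{F,S\cup Q_N}^j$. The same applies to $\Gamma^+$. This notion passes to inverse limits, and to $L$-vector spaces through lattices. It defines cohomology groups for which Poitou–Tate duality and the Euler characteristic formula hold, by passage to the limit [Sw].

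By Chebotarev's theorem, for each $\gamma\in\Gamma$ there is a new ultraprime whose Frobenius agrees with $\gamma$ on countably many given continuous functions.

**(2.2)** Consider finite-dimensional continuous $\Gamma^+$-modules $W$ with the following properties.

– $W$ is de Rham at $\ell$.

– Each constituent $U$ is *generic*: at $w\in S$, the Weil–Deligne representation of $U^\vee(1)$ does not contain the trivial one. This holds if $U$ is pure of weight $0$.

– At each TW prime, $\varphi_v$ and $\sigma_v$ act trivially on the generalized $1$-eigenspace of $\varphi_v$.

Let $C(W)$ be the Selmer complex with the Bloch–Kato conditions at $S$ and, unless otherwise stated, the unramified conditions at the ultraprimes. Write $H^i(W)$ for its cohomology and $h^i$ for the dimensions. Only $i=0,1,2$ occur, $H^2$ is dual to the dual Selmer group, and
$$\chi(W):=h^1-h^0-h^2=\sum_{w\mid\ell}\dim D_{dR,w}(W)/\mathrm{Fil}^0-\sum_{w\mid\infty}\dim W^{c_w}.$$
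For a $\Gamma$-module we use the induced module. If $U,U'$ are irreducible and self-dual, and $U\oplus U'$ has distinct Hodge–Tate weights, then
$$\chi(\mathrm{Hom}(U,U'))=0,\qquad\chi(\mathrm{End}\,U)\le0.$$
Here $c$ acts on $\mathrm{End}\,U$ by minus the adjoint. Equality holds exactly when the pairing is symmetric for every complex conjugation.

By genericity $H^1_f=H^1_g$ at $S$, and the dimension of the space of local cocycles is additive. So $C$ is an exact functor. It extends to finite modules over a power series ring over $L$ whose finite-length quotients are as above. For a free module it gives a complex of finite free modules in degrees $0,1,2$, compatible with base change. Over the residue field of a prime ideal we define it using a lattice.

For a TW prime $v$ and $e\in W^{\varphi_v}$ there is a class $[v,e]\in H^2(W)$. Its pairing with a dual Selmer class $\kappa$ is $\pm\kappa(\varphi_v)(e)$. We have $\sum_v[v,e_v]=0$ exactly when some cocycle has residue $e_v$ at each $\sigma_v$ and satisfies all the other local conditions.

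**(2.3)** A *homothety* of a representation $V$ is an element $\gamma\in\Gamma$ acting as a scalar, with $\varepsilon(\gamma)$ of infinite order.

**Lemma**: *Let $\rho:\Gamma\to\mathcal B^\times$ be continuous and generate the finite-dimensional algebra $\mathcal B$. Assume that the sum $V$ of the simple $\mathcal B$-modules has a homothety. Let $\gamma_0$ be regular on $V$, with $\varepsilon(\gamma_0)=1$ and eigenprojectors $e_a\in\mathcal B$. Suppose that $W$, with any local conditions at the given ultraprimes, is a $\Gamma$-quotient of the span of the conjugates of the $e_a$.*

*Then $H^2(W)$ is spanned by classes $[v,e_a]$ for new TW primes $v$ with $\rho(\varphi_v)=\rho(\gamma_0)$. We can take $\varphi_v$ arbitrarily close to $\gamma_0$ in finitely many other representations.*

*Proof*: Let $\Gamma_1$ be the kernel of $(\rho,\varepsilon)$. The $\ell$-adic Lie group $\Gamma/\Gamma_1$ is an extension of a group with reductive Lie algebra by a unipotent group. The homothety acts unipotently on the Lie algebra of the latter, and it has only the eigenvalue $\varepsilon(\gamma)$ on $W^\vee(1)$. Hence $H^1(\Gamma/\Gamma_1,W^\vee(1))=0$.

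So a dual Selmer class $\kappa\ne0$ restricts to a non-zero equivariant homomorphism on $\Gamma_1$. There are therefore $\delta\in\Gamma_1$ and $a$ with $\kappa(\delta)(e_a)\ne0$. Take $\varphi_v=\delta^m\gamma_0$ for a suitable highly divisible $m$, and repeat. ∎

**(2.4)** In this paragraph, and from (3.4) to the end of chapter 6, $\Pi$ is tempered and the constituents of $r$ are strongly irreducible. We fix a regular $\gamma_0\in G_{F(\zeta_{\ell^\infty})}$ in the identity component of the monodromy group. The set $Q$ consists of TW primes with $\varphi_v$ close to $\gamma_0$ on $r$. Put
$$\Lambda=O[[s_{v,a}:v\in Q,\ 1\le a\le n]],\qquad q=n|Q|.$$
In chapter 5 there will be a further set $J$ of ultraprimes.

Take the universal self-dual pseudodeformation ring of $\bar r$ for $G_{F,S\cup Q_N\cup J_N}$. At $\ell$ we impose semistability over a fixed, sufficiently large extension, with weights in a fixed range [WWE]. For $v\in Q$ adjoin diamond operators $1+s_{v,a}$ and elements $U_{v,a}$ subject to
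$$\mathrm{tr}(\sigma_v^i\varphi_v^j)=\sum_a(1+s_{v,a})^iU_{v,a}^j.$$
For $v\in J$ adjoin a root $U_v$ of the characteristic polynomial of $\varphi_v$. Let $R_N$ be the relevant local factor, and $\mathcal E_N$ its Cayley–Hamilton algebra.

The Galois groups involved have a bounded number of generators. So there are a noetherian limit $R$ and a finite $R$-algebra $\mathcal E$, which agree with $R_N$ and $\mathcal E_N$ modulo each power of the maximal ideal for almost all $N$. Elements and relations of $R$ are limits of elements and relations of the $R_N$. By Liu's theorem [Li], finite-dimensional $\mathcal E$-modules are de Rham.

Write $V_x$ for the semisimple representation at a point $x$. Let $\mathcal X\subset\mathrm{Spec}\,R[1/\ell]$ be an open neighbourhood of $\Pi$ on which the $\varphi_v$, $v\in Q$, are regular, and on which the following holds:

$(*)$ $V_x$ has the Hodge–Tate weights of $r$, its conductors at $S$ are at least those of $r$, and $\mathrm{End}\,V_x$ is generic. At one fixed good place $w$, no two Frobenius eigenvalues have ratio $Nw$.

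Condition $(*)$ can be imposed uniformly in $N$ and $Q$. Form the free product of the decomposition groups concerned and of finitely many elements generating the image of $r$. Failure of $(*)$ is a closed, conjugation invariant condition on the representations of this group that are semistable as above [Ki]. So a fixed function of the traces, non-zero at $r$, vanishes wherever $(*)$ fails. A parameter satisfying $(*)$ is tempered.

On $\mathcal X$ the representations $V_x=\bigoplus V_i$ are multiplicity free, so $\mathcal E$ is locally a generalized matrix algebra [BC]. Its off-diagonal modules are generated, as an algebra, by duals of the groups $H^1(\mathrm{Hom}(V_j,V_i))$.

Suppose that the $V_i$ are strongly irreducible and each has the Hodge–Tate weights of a summand of $r$. Then $V_x$ has a homothety. Indeed, on an open subgroup of the diagonal $\mathbb Z_\ell^\times$ in the idèles, purity gives $\det V_i=\varepsilon^{(1-n)\dim V_i/2}$. Project a corresponding element of the Lie algebra of the image to the centre.

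## 3 Patched cohomology

**(3.1)** In (3.1)–(3.3), $G$ and $\Pi$ are arbitrary. For a TW prime $v$, let $(b_\alpha)$ be the multiplicities of the eigenvalues of $r(\varphi_v)$. Let $K_0(v_N)$ be the parahoric subgroup of this type. Let $K_1(v_N)$ be the kernel of the $\ell$-parts of the determinants of its blocks. Let $\Delta_N$ be the product of the quotients $K_0/K_1$, and $\Lambda=O[[s_{v,\alpha}]]\to O[\Delta_N]$ the natural surjection.

The complex $C_N=R\Gamma(X_{K_1(Q_N)},\xi)$, formed with a lattice in $\xi$, is perfect over $O[\Delta_N]$. If $K$ is not neat, we use a neat normal subgroup and the corresponding idempotent. Bounded denominators will be harmless.

Among the Hecke operators we include the commutative Hecke algebras of the Levi subgroups at $Q$. On an eigenvector they give the characteristic polynomial of $\varphi_v$ on the block $\alpha$, where $\sigma_v$ has eigenvalue $1+s_{v,\alpha}$. Eigensystems in $H^*(C_N)[1/\ell]$ are called *classical points*.

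**(3.2)** Let $B^+$ be a complete noetherian local $\Lambda$-algebra with finite residue field, and $B=B^+[1/\ell]$. Represent the $C_N$ by finite free complexes. Take the ultraproduct of the $C_N\otimes B^+/\mathfrak m^k$, pass to the inverse limit over $k$, and invert $\ell$. Call the result $\mathbf C_B$.

By maps and homotopies between such complexes we mean those obtained in the same way from sequences of matrices. Endomorphisms then have an alternating trace $\mathrm{Tr}\in B$, which depends only on the homotopy class. The group $\Gamma$, restricted to the reflex field, and sequences of Hecke operators act up to homotopy.

**(3.3) Proposition**: *Let $A=O[[s/\ell^k]][1/\ell]$ with $k$ large. There is an idempotent $e$ of $\mathbf C_A$ up to homotopy, a power series in a Hecke operator, with the following properties.*

(1) *The modules $W^i=eH^i(\mathbf C_A)$ are finite free, with fibre $H^i(X_K,\xi)[\Pi]$ at $s=0$.*

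(2) *For $y$ commuting with $e$, $\mathrm{Tr}(ey)$ is the alternating trace of $y$ on the $W^i$.*

(3) *A sequence of Hecke operators vanishing at all classical points is nilpotent on $W^i$. So each Hecke eigensystem in a fibre of $W^i$ has a continuous semisimple Galois representation.*

*Proof*: First let $s=0$. Since $q_v=1$, the Iwahori–Hecke algebra at $Q$ acts through $\Theta\rtimes\mathfrak S$. Here $\Theta$ is a ring of Laurent polynomials and $\mathfrak S$ is the Weyl group. Let $\mathfrak S_0$ be the Weyl group of the Levi subgroup.

At the point given by $\Pi$, the ring $\Theta^{\mathfrak S_0}$ is étale over $\Theta^{\mathfrak S}$. So there is an element $\sum a_i\otimes b_i$ killing the diagonal ideal, with $\delta=\sum a_ib_i$ non-zero at this point. For $w\notin\mathfrak S_0$ we have $\sum a_iw(b_i)=0$. Hence
$$\sum_ia_i\Big(\sum_{w\in\mathfrak S}w\Big)b_i=\delta\sum_{w\in\mathfrak S_0}w.$$
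Thus at level $K_0$ the operator $\delta$ factors through finitely many copies of $R\Gamma(X_K,\xi)$. The localization at our point is therefore finite-dimensional and is cut out by a Hecke operator $h$ that is idempotent at $s=0$. The stabilizer of the point lies in $\mathfrak S_0$, so this localization is $H^*(X_K,\xi)[\Pi]$.

Over $A$, the operator $h^2-h$ is homotopic to a chain map divisible by an arbitrarily large power of $\ell$. The usual power series gives the idempotent $e$. At $s=0$ the cone of $1-e$ is homotopy equivalent to a finite complex. By the homological perturbation lemma, whose series converge for large $k$, the same holds over $A$. As $e$ factors through this cone, $e\mathbf C_A$ is perfect and has the traces stated in (2).

The cohomology groups at $s=0$ have different weights in different degrees. So all connecting maps over artinian quotients at $s=0$ vanish. This gives (1) after increasing $k$.

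For $y$ as in (3), all traces $\mathrm{Tr}(ey^m\gamma)$ with $m\ge1$ vanish, because they can be computed on rational cohomology. Frobenius separates the degrees, so $y$ is nilpotent. ∎

**(3.4)** We return to (2.4) and to the groups of (1.3)(b). At $S$ we take the newvector level of $\Pi$, and at $J$ the parahoric level of type $(1,n-1)$.

The pairing (1.5) extends to $\mathbf C_B$. Indeed, at $v\in Q$ the Hecke algebra of $K_1(v_N)$ becomes in the limit a group algebra of monomial matrices, in which the Poincaré adjoint is inversion. Conjugate $\theta$ by the longest Weyl element, so that it preserves the level, and compose the pairing with that element. The result is perfect and $B$-bilinear, and all our Hecke operators are self-adjoint.

For a definite group, or a product of such groups, $C_N$ is a module. Its localization $M_N$ is an $R_N$-module. We write $\mathbf M$ for the limit.

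**(3.5) Lemma**: *Fix finitely many such modules and complexes. Let $Y$ be a component of $\mathcal X$ along which $R$ is generically étale over $\Lambda$. For each module $M$ there is an integer $m_M(Y)\ge0$ with the following properties.*

(1) *For some $f=\lim f_N\in R$, non-zero on $Y$, every classical point with $f_N\ne0$ has multiplicity $m_M(Y)$ in $M_N$.*

(2) *If $m_M(Y)\ne0$, then for every $f$ which is non-zero on $Y$, and almost all $N$, some classical point of $M_N$ has $f_N\ne0$.*

(3) *In a localization of $\mathbf M$ at a closed point of $Y$, each branch of $Y$ has generic multiplicity $m_M(Y)$.*

*Proof*: Suppose that some $f$, non-zero on $Y$, vanishes at all classical points. After multiplication by a power of the discriminants of the $\varphi_v$, it kills $M_N$, and we take $m_M(Y)=0$. Otherwise, identities valid at all classical points hold on $Y$.

Write $R$ as a quotient of $\Lambda[[X_1,\dots,X_b]]$. Choose $b$ relations whose Jacobian $g$ is non-zero on $Y$, and lift them to relations $F_i$ of $R_N$. Write
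$$F_i(X)-F_i(X')=\sum_jF_{ij}\,(X_j-X'_j),\qquad\mathfrak d_N=\det(F_{ij}).$$
Then $\mathfrak d_N$ kills the diagonal ideal of $R_N\widehat\otimes_\Lambda R_N$ and restricts to $g_N$ on the diagonal. Where $g_N(x)\neq0$, the operator $\mathfrak d_N(x,\cdot)$ is $g_N(x)$ times the projector onto the $x$-eigenspace. So $g'_N=(1\otimes\mathrm{Tr}_{M_N})\mathfrak d_N$ has value $g_N(x)m(x)$, where $m(x)$ is the multiplicity.

By (1.3), the multiplicities at points satisfying $(*)$ have a bound $m_0$. Hence $\prod_{j\le m_0}(g'-jg)$ vanishes on $Y$, and $g'=m_M(Y)g$ there for an integer $m_M(Y)$. For $f$ take the product of $g$, the other factors $g'-jg$, and the function defining $(*)$. This gives (1) and (2).

In the same way, over $Y$ the projector $g^{-1}\mathfrak d$ has vanishing $(m_0+1)$-st exterior power and trace $m_M(Y)$. Its image lies in the localization, because the Hecke operators act on it through $Y$. This gives (3). ∎

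For the definite group of rank $n$ we write $m(Y)$, and we call $Y$ *automorphic* if $m(Y)\ne0$. If the $\varphi_v$, $v\in J$, are generically regular on $Y$, then $(*)$ and (1.3) give $m(Y)\le1$.

**(3.6) Lemma**: *Let $x\in\mathcal X$ be a closed point at which $R$ is quasi-finite over $\Lambda$. Assume that the components of dimension $q$ through $x$ are generically étale. Then over the completion $A_x$ of $\Lambda$ at $x$, the module $\mathbf M$ has a localization $W_x$ at $x$. It is finite free and carries a perfect pairing.*

*Proof*: Work over an artinian quotient of $A_x$, in the commutative ring generated by all sequences of Hecke operators. Let $I$ be generated by the $X_i-X_i(x)$. The relations of $R$ give $I^m=I^{m+1}$ for large $m$. So $I^m$ is generated by an idempotent, and the complementary factor is a quotient of $\widehat R_x$. This defines an orthogonal direct summand. In the limit it is topologically free, and it has finite rank by (3.5)(3). ∎

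## 4 The family through a cuspidal parameter

**(4.1)** We now assume that $F$ and $\Pi$ come by quadratic base change from a field as in (1.3)(b), that all places of $S$ split over $F^+$, and that $d>2n$.

The fibre $\mathcal E_\Pi$ does not depend on $Q$. It is spanned by the identity component of its monodromy group, by strong irreducibility. Conjugates of a maximal torus are dense in that component, so conjugates of the eigenprojectors of $\gamma_0$ span $\mathcal E_\Pi$. By (2.3) we can choose $Q$, with $|Q|\ge3$, such that the classes $[v,e_a]$ span $H^2(\mathcal E_\Pi)$ and the classes $[v,1]$ span $H^2(L)$. We require the same for all sums of cuspidal factors of $\Pi$. Any larger $Q$ has these properties too.

For a cuspidal factor, (3.3) for the definite group gives a module of rank one, hence a family of pseudorepresentations. The sum of these families is a homomorphism $R\to A$. Let $\widehat A=L[[s]]$, with fraction field $\mathcal K$. Let $Z$ be the closure of the image of $\mathrm{Spec}\,\widehat A$ in $\mathcal X$.

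**(4.2) Lemma**: *Let $\mathfrak p\subset\widehat A$ have height $\le2$, and let $V_{\mathfrak p}=\bigoplus V_i$. The monodromy group is $\prod GL(V_i)$, and each $V_i$ is self-dual.*

*Proof*: For some $v\in Q$, the prime $\mathfrak p$ meets $L[[s_{v,1},\dots,s_{v,n}]]$ trivially. Then $\sigma_v$ generates a maximal torus of $GL_n$. So the identity component of the monodromy group is $\prod GL(U_j)$, and $\Gamma$ permutes the $U_j$. Each $U_j$ specializes to a sum of constituents of $r$, and these are $\Gamma$-stable. Hence the $U_j$ are the $V_i$.

Suppose $V_1^*\not\cong V_1$. The logarithm of $\det V_1/\det V_1^*$, divided first by its value at $\Pi$, gives a cocycle $\Gamma^+\to\widehat A/\mathfrak p$. Its residue at $v$ is a non-empty sum $y_v=\sum_a\pm\log(1+s_{v,a})$. Thus $\sum_vy_v[v,1]=0$. Since $h^2(L)\ge d-1\ge3$, the ideal $\mathfrak p$ contains three elements with independent linear terms. This is a contradiction. ∎

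**(4.3)** For such a $\mathfrak p$, put
$$\mathfrak m=\bigoplus\mathrm{End}\,V_i,\qquad a_{ij}=h^1(\mathrm{Hom}(V_j,V_i)),\qquad\mathcal E'=\mathcal E_{k(\mathfrak p)}/\mathrm{rad}^2.$$

**Lemma**: *We have $\sum_{i<j}a_{ij}^2-\chi(\mathfrak m)\le h^2(\mathcal E')\le\mathrm{ht}\,\mathfrak p$. If every system of residues is realized by a cocycle in $\mathfrak m$, then $C(\mathfrak m)$ is acyclic. If every system is realized in $\mathcal E'$, then also all $a_{ij}=0$.*

*Proof*: The kernel of $\mathcal E'\to\mathfrak m$ is $\bigoplus_{i\ne j}\mathrm{Hom}(V_j,V_i)^{a_{ij}}$, and $c$ interchanges $(i,j)$ and $(j,i)$. By (2.2), its $H^2$ has dimension $\sum_{i<j}a_{ij}^2$. Since $H^0(\mathfrak m)=0$, the long exact sequence gives the first inequality.

The functor $H^2$ is right exact. By Nakayama's lemma, the $q$ classes $[v,e_a]$ therefore span $H^2(\mathcal E')$ and $H^2(\mathfrak m)$. The algebra $\mathcal E'$ has a basis with constant structure constants. So each derivation $\partial$ of $\widehat A/\mathfrak p$ gives a cocycle $(\partial\rho)\rho^{-1}$ in $\mathcal E'$, with residues $\partial\log(1+s_{v,a})$. This yields $q-\mathrm{ht}\,\mathfrak p$ independent relations between the classes, which proves the second inequality.

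In the last two assertions $H^2$ vanishes, and we use $\chi(\mathfrak m)\le0$. ∎

For $\mathfrak p=0$ we obtain $\mathcal E_{\mathcal K}=\mathfrak m$ and $H^1(\mathfrak m)=0$. So $Z$ is a component along which $R$ is generically étale.

**(4.4) Proposition**: *If $\Pi$ is cuspidal, then $V_{\mathcal K}$ is irreducible.*

*Proof*: A *type* is a decomposition $n=n_1+\dots+n_k$ with $k\ge2$, together with a distribution among the factors of the Hodge–Tate weights and of the labels $a$ at each $v\in Q$. A type gives a module for the product of the definite groups of ranks $n_i$. Take the levels at $S$ small enough. By (1.3), every tempered non-cuspidal classical point with regular $\varphi_v$, of either group in (1.3)(b), then occurs in one of these finitely many modules.

Their localizations at $\Pi$ vanish, by strong multiplicity one. By (3.5) there is an $f$, non-zero on $Z$, such that
$$\text{all classical points of these two groups with }f_N\ne0\text{ are cuspidal.}\tag{4.4.1}$$

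Suppose that $V_{\mathcal K}$ is reducible, so that $\dim\mathcal E_{\mathcal K}<n^2$. Multiply $f$ by an element of the corresponding Fitting ideal of $\mathcal E$, and by a suitable element of $\Lambda$. Since $m(Z)=1$, we find a cuspidal classical point $x$ with two properties. First, $V_x$ has a subrepresentation of dimension $k$ with $0<k<n$. Second, for some $v$, the eigenvalues $\zeta_a$ of $\sigma=\sigma_v$ satisfy $\prod\zeta_a^{m_a}\ne1$ for all non-zero $m\in\{-2,\dots,2\}^n$.

The determinant of the subrepresentation comes from an algebraic Hecke character $\psi$. By (1.2), choose a prime $\ell'$ away from $v$ at which the representation $r'$ of $x$ is irreducible. By Chebotarev's theorem, $\psi(g)$ is an eigenvalue of $\Lambda^kr'(g)$ for every $g$ in the monodromy group of $r'\oplus\psi$.

The element $\sigma$ has distinct eigenvalues on the root spaces of $\mathfrak{gl}_n$. So the derived Lie algebra of the monodromy group is $\bigoplus\mathfrak{sl}(U_j)$, for coordinate subspaces $U_j$. These are pairwise non-isomorphic modules for the identity component, since the Hodge–Tate weights are distinct. By irreducibility they are permuted transitively. Hence the monomial elements $w$ of the group permute the coordinates transitively.

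Write $\psi(\sigma)=\zeta^I$ with $|I|=k$. Applying the eigenvalue relation to $\sigma\cdot w\sigma w^{-1}$ gives $\zeta^{2I}=\zeta^{I'}\zeta^{w^{-1}I'}$ for some $I'$. Therefore $I=I'=w^{-1}I$ for all $w$, a contradiction. ∎

**(4.5) Proposition**: *If $\Pi$ is cuspidal, then $V_{\mathfrak p}$ is irreducible for every $\mathfrak p$ of height one.*

*Proof*: For $n\le2$, the representation $r$ itself is irreducible, by class field theory and strong multiplicity one. Let $n\ge3$, and suppose $V_{\mathfrak p}$ reducible. By (4.3) and (4.4) we have $V_{\mathfrak p}=V_1\oplus V_2$ and $a_{12}=1$. Say $\dim V_1\ge2$. Over $\widehat A_{\mathfrak p}$, with uniformizer $\varpi$, the representation has the form
$$\begin{pmatrix}\rho_1&b\\ \varpi^ec'&\rho_2\end{pmatrix},\qquad e\ge1,$$
where $b$ and $c'$ reduce to non-trivial extension classes.

If $e\ge2$, then $\partial\varpi^e\equiv0$ for every derivation $\partial$ of $\widehat A$. Differentiating $\rho_1,\rho_2,b,c'$ then gives a cocycle in $\mathcal E'$ for each $\partial$. By (4.3) this forces $a_{12}=0$. So $e=1$.

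Apply (3.3) in signature $(n-2,2)$. We get a module $W$ of rank $\binom n2$ in the middle degree. By (4.4.1) and (1.3), for every Hecke operator $y$, the trace of $f_Ny$ on $C_N$ is $\binom n2$ times its trace on $M_N$. So the only Hecke eigensystem of $W_{\mathcal K}$ is that of $V_{\mathcal K}$.

Restrict to $F'$. By (1.4), the eigenvalues of each $\gamma$ on $W_{\mathcal K}$ are among those on $\Lambda^2V_{\mathcal K}\otimes\varepsilon$. The monodromy group of $V_{\mathcal K}$ is $GL_n$, so comparing dimensions gives
$$W_{\mathcal K}\cong\Lambda^2V_{\mathcal K}\otimes\varepsilon.$$

By (3.4), $W\otimes k(\mathfrak p)$ is isomorphic to its twisted conjugate dual. By (4.2), its constituents $\Lambda^2V_1$, $V_1\otimes V_2$, $\Lambda^2V_2$ (twisted, and omitted if zero) are distinct and have the same property. Every irreducible subrepresentation is thus also a quotient, and $W\otimes k(\mathfrak p)$ is semisimple.

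Consider the product of the two ideals of matrix entries linking $\Lambda^2V_1$ and $V_1\otimes V_2$. It is defined by traces, so it does not depend on the lattice. Computed in $W$, it lies in $(\varpi^2)$. Computed from the displayed matrix, it is $(\varpi)$, because $\mathrm{Hom}(V_1,V_2)$ injects into $\mathrm{Hom}(\Lambda^2V_1,V_1\otimes V_2)$, and likewise in the other direction. This is a contradiction. ∎

## 5 Raising and lowering the level

**(5.1) Proposition**: *Let $\Pi=\pi_1\boxplus\pi_2$ with $\pi_i$ cuspidal, and let $V_1,V_2$ be their families. Then $C(\mathrm{Hom}(V_2,V_1))$ is acyclic at all primes of $\widehat A$ of height $\le1$.*

The proof occupies this chapter. We first note:
$$Z\text{ is the only automorphic component through }\Pi.\tag{5.1.1}$$
Indeed, $Z$ has multiplicity one for the product of the two smaller groups. By (3.5) and (4.4), it is approximated by sums of two cuspidal parameters with the infinity types and conductors of $\pi_1,\pi_2$. So $m(Z)=1$ by (1.3)(b). The localization at $\Pi$ has rank one, which gives (5.1.1).

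Suppose that the proposition fails. By (4.3) and (4.5), there is then a prime $\mathfrak p$ of height one with $a_{12}=1$ and $C(\mathfrak m)$ acyclic. We will construct a second automorphic component through $\Pi$.

We shall enlarge $Q$ several times. A point is then regarded as a point of the new space, with the new variables equal to zero.

**(5.2)** Take a very general closed point $z$ of the closure of $\mathfrak p$ in $\mathcal X$. Then $V_z=V_1\oplus V_2$ has monodromy group $GL(V_1)\times GL(V_2)$. Also $C(\mathfrak m)$ is acyclic, so the reducible locus near $z$ is $Z$, with completed local ring $A_z$. The Selmer complex of $\mathrm{Hom}(V_2,V_1)$ is $[A_z\xrightarrow{\eta}A_z]$ for some $\eta$ vanishing at $z$.

A tangent vector of $Z$ lifts to a cocycle in $\mathcal E'_z$ exactly when $d\eta$ kills it. We have $h^2(\mathcal E'_z)=1$. By (2.3) we may therefore assume $d\eta\ne0$. The divisor $D=\{\eta=0\}$ is then smooth at $z$, and its closure contains $\Pi$.

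Add one more TW prime $v_0$. Move $z$ along $D$ so that the $1+s_{v_0,a}$ are multiplicatively independent elements of $\mathbb Z_\ell^\times$. Multiplying suitable $\ell$-adic powers of $\sigma_{v_0}$ and of a homothety, we obtain a regular element $\gamma_*$ with the following properties. The number $\varepsilon(\gamma_*)$ has infinite order. The eigenvalues satisfy $\alpha_a=\varepsilon(\gamma_*)\alpha_b$ for exactly one pair, say $(a,b)=(1,2)$. The eigenvalue $\alpha_1$ belongs to $V_1$, and $\alpha_2$ to $V_2$.

Choose ultraprimes $v_1,v_2$ whose Frobenius elements act as $\gamma_*$ on $V_z\oplus\varepsilon$. As in (2.3), we arrange that the dual Selmer class of $\mathrm{Hom}(V_2,V_1)$ is non-zero at each of them. Allowing ramification at one of the $v_i$ then does not enlarge the Selmer group.

Near $z$, put $u_i=\alpha_1-q_{v_i}^{-1}\alpha_2$, formed with the eigenvalues of $\varphi_{v_i}$, and put $N_i=\log\sigma_{v_i}$. Then $N_i$ has only the matrix entry $(1,2)$, and
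$$u_iN_i=0.$$
Let $\varpi_i$ be the restriction of $u_i$ to $Z$. Apply (2.3) to $\mathcal E'_z$ with the local conditions "unramified and $du_i=0$". We may then assume that $d\eta,d\varpi_1,d\varpi_2$ are independent.

**(5.3) Lemma**: *Let $x$ be a point near $z$, unramified at $v=v_i$, at which (3.6) applies. Let $w\in W_x$ be of hyperspecial level at $v$. Its component for $U_v=\alpha_1$ at parahoric level has self-pairing $u_i\langle w,w\rangle$ times a unit.*

*Proof*: Let $t$ be the diagonal matrix defining $U_v$. It is also the Atkin–Lehner element in (1.5). Up to explicit non-zero constants, $\langle U_v^mw,w\rangle$ at parahoric level is the spherical matrix coefficient of $w$ at $t^{m+1}$. By Macdonald's formula, it is a constant times
$$\langle w,w\rangle\sum_a\alpha_a^{m+1}\prod_{b\ne a}\frac{\alpha_a-q_v^{-1}\alpha_b}{\alpha_a-\alpha_b}.$$
The operator $U_v$ is self-adjoint, so the term $a=1$ gives the result. ∎

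**(5.4)** Take $J=\{v_i\}$. At $z$ the two off-diagonal modules of $\mathcal E$ are cyclic. So the reducibility ideal is principal, say $(\omega)$, with quotient $A_z$. Thus $\widehat R_z$ is a quotient of $A_z[[\omega]]$.

Let $Y_i=\{u_i=0\}$. As $u_i\equiv\varpi_i\pmod\omega$, its local ring is a quotient of a regular ring of dimension $q$. In that ring, $\omega=0$ defines the divisor $\{\varpi_i=0\}$ of $Z$.

**Lemma**: *$Y_i$ is smooth of dimension $q$ at $z$. If it is generically étale over $\Lambda$, it is automorphic.*

*Proof*: Let $x$ be a general closed point of $\{\varpi_i=0\}\subset Z$. There $\eta\ne0$, so there are no unramified extensions, and $N_i$ generates its off-diagonal module. Hence $u_i\omega=0$ near $x$, and the space is $Z\cup Y_i$.

Suppose that $\dim Y_i<q$, or that $Y_i$ is generically étale and not automorphic. In both cases (3.6) applies at $x$, and $W_x$ is unimodular of rank one. By (5.3) it contains a vector whose self-pairing is $\varpi_i$ times a unit. This is impossible, because $\varpi_i$ is a prime element. ∎

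**(5.5)** On $Y_1$ the off-diagonal module is free of rank one. Write $N_1$ as $\eta_1$ times a generator. Then $\eta_1(z)=0$, and the locus $\{\eta_1=u_2=0\}\subset Y_1$ has dimension $\ge q-2$. Its intersection with $\{\omega=0\}$ lies in $\{\eta=\varpi_1=\varpi_2=0\}$, which has dimension $q-3$.

So this locus contains points $y$ arbitrarily near $z$ with $V_y$ irreducible. By continuity, the Lie algebra of the monodromy group of $V_y$ contains the root spaces within the two blocks, and $\Gamma$ does not interchange the blocks. Since $\sigma_{v_0}$ separates the root spaces, this Lie algebra contains $\mathfrak{sl}_n$.

Take $J=\{v_1,v_2\}$. For $I\subset\{1,2\}$, define near $y$
$$Y_I=\{u_i=0\ (i\in I),\ N_i=0\ (i\notin I)\},\qquad\Sigma=\bigcap_IY_I.$$
Their tangent spaces give local conditions for $\mathrm{End}\,V_y$ at $J$. Write $H^j_I$ and $H^j_\Sigma$ for the resulting cohomology. The condition $I$ does not change the Euler characteristic $\chi\le0$, and the condition $\Sigma$ lowers it by $2$.

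By (2.3), assume that the classes $[v,e_a]$ span $H^2_\Sigma$. The tangent space of $\Sigma$ then has dimension $q-2+\chi$. As $\dim\Sigma\ge q-2$, we get $\chi=0$, and $\Sigma$ is smooth of dimension $q-2$. Each $Y_I$ has a tangent space of dimension $q$.

These facts persist if we enlarge $Q$ or move $y$ slightly along $\Sigma$. The closure of $\Sigma$ continues to contain $z$, and $\Sigma$ lies in both $Y_1$ and $Y_2$.

**Lemma**: *After such changes, $H^1_I=0$ for all $I$.*

*Proof*: Make $\sum_Ih^1_I$ minimal, and fix $I$. Let $V_B$ be the universal first order deformation over $B=L\oplus(H^1_I)^\vee$. The scalars in $\mathrm{End}\,V_y$ have acyclic Selmer complex, by class field theory. So $\det V_B$ is constant.

The image of $V_y$ has reductive Lie algebra, hence no cohomology in $\mathfrak{sl}(V_y)$. Therefore the monodromy group of $V_B$ contains $SL(V_B)$. The conjugates of the eigenprojectors then span
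$$\mathfrak e=\{X\in\mathrm{End}_BV_B:\mathrm{tr}\,X\in L\}.$$
We have an exact sequence
$$0\to\mathfrak{sl}(V_y)\otimes(H^1_I)^\vee\to\mathfrak e\to\mathrm{End}\,V_y\to0.$$
At $J$, give $\mathfrak e$ the condition that the deformation lies on $Y_I$ and its reduction lies on $\Sigma$. This induces the conditions $I$ and $\Sigma$ on the outer terms. By (2.3), enlarge $Q$ so that the classes $[v,e_a]$ span $H^2(\mathfrak e)$.

By minimality, $\Omega_{Y_I/\Lambda}$ has constant rank along $\Sigma$ near $y$. So $V_B$ deforms along every tangent vector of $\Sigma$. This means that each cocycle in $\mathrm{End}\,V_y$ satisfying the condition $\Sigma$ lifts to $\mathfrak e$, with the same residues at $Q$.

Hence $H^1(\mathfrak e)\to H^1_\Sigma$ is surjective and $H^2(\mathfrak e)\to H^2_\Sigma$ is injective. It follows that $H^2_I\otimes(H^1_I)^\vee=0$. Finally $h^1_I=h^2_I$. ∎

**(5.6) Proof of (5.1)**: Each $Y_I$ is now a closed subscheme of $\mathrm{Spec}\,A_y$ with the same tangent space. In particular, $Y_1$ and $Y_2$ are étale at $y$. They are automorphic by (5.4).

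Put $f_2=u_2|Y_1$ and $f_1=u_1|Y_2$, as elements of $A_y$. In the tangent space of $Y_{\{1,2\}}$, the hyperplane $df_i=0$ is the hyperplane $dN_i=0$. These two hyperplanes meet in the tangent space of $\Sigma$. So $f_1,f_2$ are part of a regular system of parameters.

Suppose that $Y_\emptyset$ is not an automorphic component at hyperspecial level. By (3.5), it does not occur at the parahoric levels either, since the classical points approximating it are unramified at $J$. So $W_y$ is unimodular of rank one at level $\{v_1\}$ and at level $\{v_2\}$.

At level $\{v_1,v_2\}$, the generic fibre of $W_y$ is the orthogonal sum of the eigenspaces for $Y_1$, $Y_2$ and $Y_{\{1,2\}}$. Each has dimension $\le1$. Enlarge $L$ so that the units which occur, and $-1$, are squares. By (5.3), the form is
$$\langle f_1,f_2\rangle\quad\text{or}\quad\langle f_1,f_2,g\rangle.$$
Since $W_y$ is unimodular, this form is isomorphic to $\langle1,1\rangle$ or $\langle1,1,1\rangle$.

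The first case is excluded by the discriminant. In the second case, the discriminant gives $g=f_1f_2$ up to squares. But $\langle f_1,f_2,f_1f_2\rangle$ is anisotropic by Springer's theorem, whereas $\langle1,1,1\rangle$ is isotropic.

So $Y_\emptyset$ is an automorphic component. It contains $\Sigma$, hence $z$, and it differs from $Z$. Near $z$, its intersection with $Z$ is cut out by one equation. The off-diagonal modules are non-zero on this intersection, so it is $D$. Thus $Y_\emptyset$ contains $\Pi$, contradicting (5.1.1). ∎

## 6 Vanishing of Selmer groups

**(6.1) Theorem**: *Let $\Pi$ be a tempered parameter over any imaginary CM field $F$, and assume that the constituents of $r_\Pi$ are strongly irreducible. Then they are self-dual, and $H^1_g(F,\mathrm{Hom}(U',U))=0$ for any two distinct constituents $U,U'$.*

*Proof*: Add self-dual characters to fill the gaps between the Hodge–Tate weights, and twist. We may thus assume that the weights are $0,\dots,n-1$ at every embedding. Restriction is injective on cohomology, so by solvable base change we may assume that we are in the situation of (4.1).

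For each cuspidal factor choose a reflexive stable lattice in its family. It is the sum of its eigenspaces for $\varphi_v$, which are reflexive of rank one. So it is free. By (4.5) it is unique up to scalars, hence self-dual. Let $V$ be the sum of these lattices over $\widehat A$.

The complex $C(\mathrm{End}\,V)$ is acyclic at the primes of height $\le1$, by (4.3), (4.5) and (5.1). At a prime of height two, the fibre of $V$ is self-dual and has distinct self-dual constituents by (4.2). So it is semisimple, and $H^0$ of the fibre vanishes. The complex is there represented by a square matrix, whose determinant is a unit in codimension one. It is therefore acyclic there too.

A minimal prime of the support of a free complex of length two has height $\le2$. Hence $C(\mathrm{End}\,V)$ is acyclic. For the fibre $V_0$ at $\Pi$, and $\mathfrak g=\mathrm{End}\,V_0$, we obtain
$$H^*(\mathfrak g)=0.$$
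In particular $\chi(\mathfrak g)=0$, so the pairings on $V_0$ are symmetric.

Let $U\subset V_0$ be an irreducible subrepresentation of dimension $k$, and suppose that it is not self-dual. Then it is isotropic. Let $\mathfrak u_1=\mathrm{Hom}(V_0/U^\perp,U)$, and let $\mathfrak u_2$ be the nilradical of the stabilizer of $U\subset U^\perp$. Both are $\Gamma^+$-submodules of $\mathfrak g$, so
$$\chi(\mathfrak u_j)\le h^1(\mathfrak u_j)=h^0(\mathfrak g/\mathfrak u_j)\le n.$$

Fix an embedding, and let $I$ and $I'$ be the sets of Hodge–Tate weights of $U$ and of $V_0/U^\perp=U^*$. The number of negative weights in $\mathfrak u_1\oplus\mathfrak u_2$ is
$$\#\{a<b:a\in I,\ b\notin I\}+\#\{a<b:a\notin I',\ b\in I'\}=k(n-k)+\textstyle\sum I'-\sum I.$$
The character $\det U$ is algebraic and pure, so $\sum I=\sum I'$. The fixed space of each complex conjugation has dimension
$$k(k-1)+k(n-2k)=k(n-k-1).$$
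Therefore $\chi(\mathfrak u_1)+\chi(\mathfrak u_2)=kd>2n$, a contradiction.

So every irreducible subrepresentation of $V_0$ is self-dual, and it splits off. Hence $V_0\cong r$, and the theorem follows from $H^1(\mathfrak g)=0$. ∎

## 7 The congruence relation and semisimplicity

**(7.1)** Let $G$ be as in the introduction, let $\Pi$ be any parameter, and put $H=H^i(X_K,\xi)[\Pi]$. By (1.6), choose a Galois CM field $F'\supset FE$ over which the constituents $r_\omega$ of $\bigoplus r_i$ are strongly irreducible. From now on $\Gamma$ is the ultrapower of $G_{F'}$.

By (1.2), choose $\gamma_0\in G_{F'(\zeta_{\ell^\infty})}$ which is regular on $\bigoplus_\omega r_\omega^\tau$ for every $\tau\in\Phi$. Let $\mathcal I$ be the set of all its eigenlines, for all $\tau$, and put $T=\mathbb G_m^{\mathcal I}$. A *root* is a character $\beta-\beta'$ of $T$, where $\beta\ne\beta'$ belong to the same $\tau$.

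Take $|\mathcal I|$ ultraprimes $v$ of $F'$ of degree one with Frobenius $\gamma_0$. Each gives a TW prime of $F$ for every $\tau\in\Phi$, and so gives variables $s_{v,\beta}$ for $\beta\in\mathcal I$. Choose vectors $x_v\in\mathbb Z_\ell^{\mathcal I}$ which form a basis over $\mathbb Q_\ell$, each with $\mathbb Q$-linearly independent coordinates. Restrict the module $W^i$ of (3.3) to the line
$$1+s_{v,\beta}=\exp(t\,x_{v,\beta}),\qquad t\in\mathbb Z_\ell\text{ small}.$$
Call its fibres $W_t$, so that $W_0=H$.

Let $t\ne0$. Let $W$ be a generalized Hecke eigenspace in $W_t$, and let $V=(V^\tau)$ be the conjugates of its Galois representation. The eigenvalues of $\varphi_v$ on $V$ fall into clusters indexed by $\mathcal I$, with projectors $e_{v,\beta}$. These define a torus $T_v\cong T$ in $GL(V)$. The semisimple part of $\sigma_v$ is $\exp(tx_v)\in T_v$, and its powers are dense in $T_v$. We fix one $v$ and identify $T$ with $T_v$.

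**(7.2) Lemma**: *The image of $\Gamma$ in $GL(V)\times\mathbb G_m$, where the second component is $\varepsilon$, contains an open subgroup of $T(\mathbb Q_\ell)$.*

*Proof*: The Lie algebra of the image is the sum of its centre and a semisimple algebra, which is algebraic. Its algebraic hull over $\mathbb Q_\ell$ contains $\mathrm{Lie}\,T_v(\mathbb Q_\ell)$ for every $v$. The central projection of an element of the hull is determined by its traces on the isotypic components of $V\oplus\varepsilon$.

The rank of $e_{v,\beta}$ on such a component does not depend on $v$. Indeed, for small $t$, the operator $e_{v,\beta}e_{v',\beta}e_{v,\beta}$ is invertible on the image of $e_{v,\beta}$, because its characteristic polynomial is close to the one at $t=0$.

So the element $\sum c_vx_v$ of $\mathrm{Lie}\,T(\mathbb Q_\ell)$ has the same central projection as $\sum c_v\log\sigma_v$. It therefore lies in the Lie algebra of the image. ∎

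**(7.3)** Let $\mathbf G$ be the monodromy group of $V\oplus\varepsilon\oplus W$. Represent elements of $\Gamma$ by Frobenius elements at ultraprimes. Then (1.4) gives:
$$\text{the eigenvalues of }g\in\mathbf G\text{ on }W\text{ are among those on }r_\mu(V).\tag{7.3.1}$$
So the kernel $\mathbf U$ of $\mathbf G\to GL(V)\times\mathbb G_m$ is unipotent. The torus $T$ lifts to $\mathbf G$, uniquely up to conjugation by $\mathbf U$.

**Proposition**: *Every weight of $T$ on $\mathrm{Lie}\,\mathbf G$ is an integer multiple of a root, or zero.*

*Proof*: Let $\gamma\in\Gamma$ map to an element $s\in T(\mathbb Q_\ell)$ on which no root is trivial. We claim that $\gamma$ commutes with some lift of $T$.

By (7.2), approximate $\gamma$ by elements $\gamma'$ whose images $s'\in T$ separate the weights $\lambda$ of $T$ on $r_\mu(V)$. The generalized eigenspaces of $\gamma'$ on $W$ are then the weight spaces of a lift of $T$ which commutes with $\gamma'$.

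Choose polynomials $P_\tau$ such that the values $P_\tau(s_\beta)$ are $\mathbb Q$-linearly independent. Put
$$y=\sum_\tau\sum_{j\le a_\tau}P_\tau(X_{\tau,j})\in\mathcal A.$$
Represent $\gamma'$ by an ultraprime. By (1.4), $y$ gives an operator on $W$ which commutes with $\gamma'$ and is bounded independently of $\gamma'$. The joint eigenvalues of $(\gamma',y)$ have the form
$$\Big(\lambda(s'),\ \sum_\beta\lambda_\beta P_\tau(s'_\beta)\Big).$$
So $\gamma'$ and $y$ have the same spectral projectors. The eigenvalues of $y$ stay apart as $s'\to s$, so these projectors are bounded. A convergent subsequence defines a lift of $T$ commuting with $\gamma$. This proves the claim.

Let $\mathbf U_0$ be the Zariski closure of the intersection of $\mathbf U$ with the image of $\Gamma$. The image of $\Gamma$ in $\mathbf G/\mathbf U_0$ has reductive Lie algebra. Hence $T$ acts trivially on $\mathbf U/\mathbf U_0$, and the lifts of $T$ are conjugate under $\mathbf U_0$.

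Suppose that a weight $\nu\ne0$ is not a multiple of a root. It then occurs in $\mathrm{Lie}\,\mathbf U_0$. By (7.2), choose $\gamma$ as above with $\nu(s)=1$, and fix a lift of $T$ commuting with it. Apply the claim to all elements of $\Gamma$ with image $s$. It follows that the map
$$\mathbf U_0\times\mathbf U_0^T\to\gamma\mathbf U_0,\qquad(g,u)\mapsto g\gamma ug^{-1}$$
is dominant.

But $\gamma u$ acts unipotently on the $\nu$-weight space, so $1-\mathrm{Ad}(\gamma u)$ is not surjective there. The differential of the map is thus nowhere surjective, a contradiction. ∎

**(7.4)** Now let $t\to0$. Since $\sigma_v$ acts trivially on $H$, the operator $t^{-1}\log\sigma_v$ on $W_t$ converges. Its eigenvalues are among the constants $\lambda(x_v)$, so its spectral projectors converge too. They define actions of $T$ on $W_t$, which lift $T$ as in (7.3), and in the limit an action of $T$ on $H$.

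Let $\mathbf H$ be the algebraic group generated by $G_{F'}$ and $T$, acting on $\bigoplus_\tau r^\tau\oplus\varepsilon\oplus H$. By strong irreducibility, its image on the first two summands is
$$\mathbf L=\prod_{\tau,\omega}GL(r^\tau_\omega)\times\mathbb G_m.$$

Relation (7.3.1) passes to the limit for every word in the generators. So the kernel $\mathbf N$ of $\mathbf H\to\mathbf L$ is unipotent.

Proposition (7.3) says that a fixed polynomial in $\mathrm{ad}(x_v)$ kills the Lie algebra generated by the logarithms of Galois elements, by $\mathrm{Lie}\,T$, and by their conjugates. This identity also passes to the limit. The limiting algebra contains the derived algebra of $\mathrm{Lie}\,\mathbf H$. Hence:
$$\text{all non-zero weights of }T\text{ on }\mathrm{Lie}\,\mathbf N\text{ are multiples of roots.}\tag{7.4.1}$$

**(7.5) Proof of the main theorem**: By (1.3)(a), it suffices to show that $G_{F'}$ acts semisimply on $H$. Suppose that it does not. Let $\mathbf G_0\subset\mathbf H$ be the closure of $G_{F'}$. Its image in $\mathbf L$ is reductive, so its unipotent radical is $\mathbf G_0\cap\mathbf N\ne1$.

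Let $P$ be an irreducible quotient of the abelianization of this radical. It is a subquotient of $\mathrm{End}\,H$, hence pure of weight $0$. A Levi decomposition of $\mathbf G_0$ gives a non-split extension of the trivial representation by $P$. All representations of $\mathbf G_0$ are de Rham, so
$$H^1_g(F',P)\ne0.\tag{7.5.1}$$
Moreover, $P$ is a direct summand of the restriction of an irreducible representation $\widetilde P$ of $\mathbf L$ which occurs in $\mathrm{Lie}\,\mathbf N$.

Suppose first that $\widetilde P$ is trivial on the centre of $\prod GL(r^\tau_\omega)$. By purity it is trivial on the factor $\mathbb G_m$ too. By strong irreducibility, the centre of the identity component of the reductive quotient of $\mathbf G_0$ then acts trivially on $P$. So $P$ has a zero weight. Consequently, a general element of $\mathbf G_0^\circ$ is regular on every $r^\tau$ and is not semisimple on $H$.

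By Chebotarev's theorem, this applies to some Frobenius element as in (1.4). But the spherical Hecke algebra acts on $H$ by a character, and the fibre of $\mathcal A$ over a regular character is reduced. So this Frobenius element acts semisimply, a contradiction.

Otherwise, by (7.4.1), all weights of $\widetilde P$ have the form $k(\beta-\beta')$. Here $k\ge1$ is fixed, $\beta$ lies in $r^\tau_\omega$, and $\beta'$ lies in $r^\tau_{\omega'}$, for fixed $\tau$ and $\omega\ne\omega'$.

Let $k=1$. Then $\widetilde P$ is the Tate twist of weight $0$ of $\mathrm{Hom}(r^\tau_{\omega'},r^\tau_\omega)$. So it is $\mathrm{Hom}(U',U)^\tau$, for two distinct constituents $U,U'$ of the part of $r|G_{F'}$ of weight $n-1$, or of the part of weight $n$. By (1.2), over a CM extension this part is a twist of the representation of a tempered parameter. Theorem (6.1) contradicts (7.5.1).

Let $k\ge2$. The weights of $\widetilde P$ are closed under root strings, so $r_\omega$ and $r_{\omega'}$ are characters. By (1.2) and (6.1), they are conjugate self-dual up to Tate twist. So $P$ is a character with $P^c=P^{-1}$. None of its Hodge–Tate weights is zero. If the weights of $r_\omega$ and $r_{\omega'}$ have the same parity, this holds because the Hodge–Tate weights of $r$ are distinct. If not, the Hodge–Tate weights of $P$ are odd multiples of $k/2$.

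Choose an algebraic character $\psi$ with $\psi\psi^c=\varepsilon^{-1}$. Theorem (6.1), applied to $\psi\oplus\psi P$, again contradicts (7.5.1). ∎
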